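\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}

\title{Equations and bases in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that it is decidable whether a finite system of equations over a free
group has a solution in which prescribed tuples of unknowns are bases. The
length of a shortest such solution is at most linear in the length of the
coefficients. This is a common generalization of the decidability theorems of
Whitehead and Makanin.
\end{abstract}

\section{Introduction}

Let $F$ be a free group of rank $n$, and let $|\cdot|$ be the word length for a
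fixed basis. A {\it system with bases} consists of finitely many equations
$w(x,p)=1$ in unknowns $x=(x_1,\dots,x_m)$ and parameters $p=(p_1,\dots,p_l)$,
together with a finite list of $n$-tuples of unknowns. Given values of the
parameters in $F$, a {\it solution} is an element of $F^m$ that satisfies the
equations and makes every listed tuple a basis of $F$.

A basis is the same thing as an automorphism. Thus we are considering equations
that may contain terms $\phi(u)$, where $u$ is a given word and $\phi$ is an
unknown automorphism. Makanin \cite{Ma} showed that solvability is decidable
when the list is empty. Whitehead \cite{Wh} did so for the equation
$\phi(u)=p$. Our main result treats all systems.

\begin{thm}\label{main}
There is an algorithm which, given $n$ and a system with bases, computes a
number $C$ with the following property. If the system has a solution for some
value of $p$, then for that value it has a solution with
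$$\sum_i|x_i|\leq C\Big(1+\sum_j|p_j|\Big).$$
\end{thm}

For $n=2$, a pair is a basis if and only if its commutator is conjugate to the
commutator of the fixed basis or to its inverse \cite{Ni}, so decidability
reduces to Makanin's theorem. For $n\geq3$ no such reduction exists, since the
set of primitive elements is not first-order definable \cite{KM}. To our
knowledge decidability was open for $n\geq 3$, even with a single listed tuple.
The closest earlier results concern equations with rational constraints
\cite{DGH}, equations twisted by a fixed finite group (see \cite{DFNT} and its
references), and primitive elements in a given subgroup \cite{CG}. For quadratic
equations without bases, a linear bound with explicit constants is proved in
\cite{KV}.

\begin{thm}\label{decide}
Solvability of systems with bases is decidable. For a fixed system, the set of
parameters for which it is solvable is in {\rm NP}. These statements and
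Theorem \ref{main} remain true if we allow conditions of the following kinds:
\begin{enumerate}
\item an unknown is primitive, or lies in the automorphic orbit of a given word;
\item an unknown lies in the free factor generated by specified entries of a
listed tuple.
\end{enumerate}
\end{thm}

\begin{proof}
Search through the tuples allowed by Theorem \ref{main}, or guess one. Bases are
recognized in polynomial time by folding. A condition of the first kind is an
equation involving one more basis. For the second kind, it suffices to express
$u\in A$, where $A$ is generated by all entries of a basis but one, say $z$.
Replacing $z$ by $z'$ gives a basis exactly when $z'\in Az^{\pm1}A$. Normal forms
in $A*\langle z\rangle$ show that this holds for both $z'=zu$ and $z'=z^{-1}u$
exactly when $u\in A$.
\end{proof}

For example, let $H_1,\dots,H_k\leq\operatorname{Aut}(F)$ be stabilizers of
finite tuples of elements and conjugacy classes. Then membership in the product
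$H_1\cdots H_k$ is decidable: take the partial products as unknown automorphisms.

The proof is a shortening argument in the sense of Rips and Sela \cite{RS}. The
usual shortening moves do not preserve bases, so we combine them with the folding
sequences of the bases. The key point is that, when several folding sequences
have long stretches in common, one automorphism shortens all of them at once. To
find it, we weigh the length of legal paths against the number of illegal turns,
as in the train track arguments of \cite{BFH1,Br}. We work in a nonstandard model
of arithmetic, in the spirit of \cite{DS}, and this lets us find $C$ by searching
for a proof. We obtain no useful estimate for $C$, and we do not treat
inequations.

\section{Labelled graphs}\label{graphs}

In this section we collect four estimates for finite graphs. Let $R$ be the rose
with $\pi_1R=F$, and let $X$ be its universal cover. A {\it labelled graph} is a
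finite graph with a map to $R$ that takes edges to edges. Its {\it volume} is its
number of edges. A path is {\it legal} if its label is reduced, and a word is
{\it read} along any path that it labels. A {\it factor graph} is a connected
labelled graph, immersed in $R$, whose fundamental group is a (possibly trivial)
free factor of $F$. A {\it natural edge} is a maximal arc whose interior vertices
have valence two.

We use Stallings folds \cite{St} and the basic properties of free factors
\cite[Section 2.6]{BFH2}. Free factors are malnormal and closed under
intersection. Chains of free factor systems have length bounded in terms of $n$.
Every finite collection of subgroups is carried by a smallest free factor system,
its {\it support}. The {\it core over $\Gamma$} of a subgroup of $\pi_1\Gamma$ is
the core of the corresponding covering space.

\begin{lem}[Bounded cancellation, see {\cite[Lemma 3.1]{GJLL}}]\label{bcc}
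Let $f:\Gamma\to J$ be a homotopy equivalence taking edges to edges, and let
$B=\vol\Gamma$. The image of a reduced path in $\tilde\Gamma$ stays within $B$ of
the geodesic joining the images of its endpoints. Hence two paths in
$\tilde\Gamma$ that map isometrically onto the same segment coincide outside
their first and last $B$ edges.\qed
\end{lem}

\begin{lem}\label{support}
Let $\Pi\to\Gamma$ take edges to edges, and let $\cZ$ be the support of the
fundamental groups of the components of $\Pi$. The cores of the members of $\cZ$
over $\Gamma$ have total volume at most $\vol\Pi$.
\end{lem}

\begin{proof}
Lift the noncontractible components to the corresponding covers. If their images
missed an edge of a core, a smaller system would carry them.
\end{proof}

\begin{lem}\label{complete}
Let $f:\Gamma\to J$ be a homotopy equivalence taking edges to edges, where
$\Gamma$ is obtained from a subgraph $K$ by attaching arcs. We can redefine $f$
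on the arcs so that it is still a homotopy equivalence and each arc maps to a
path of length at most $2(\vol K+\vol J)$.
\end{lem}

\begin{proof}
Consider homotopy equivalences $\Gamma'\to J$ extending $f|_K$, in which each
edge outside $K$ maps to an edge or to a vertex. Choose one with the fewest edges
of the first kind. Collapse the edges of the second kind and fold the image of
$K$. If a further fold were possible, it would involve an edge $e$ outside $K$.
Sliding one end of $e$ in $\Gamma'$ would then turn it into an edge of the second
kind. So the resulting graph embeds in $J$, and there are at most $\vol J$ edges
of the first kind.

Extend a spanning forest of $K$ to spanning trees of $\Gamma$ and $\Gamma'$.
Define $\Gamma\to\Gamma'$ to be the identity on $K$, to take tree to tree, and to
match up the remaining arcs with the remaining edges. This is a homotopy
equivalence, and the image of each arc crosses each edge at most twice.
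\end{proof}

In particular, a factor graph $K$ is a subgraph of a labelled graph $\Gamma$,
homotopy equivalent to $R$, of volume $B\leq(2n+1)(\vol K+n)$. By Lemma
\ref{bcc}, a reduced word of length greater than $2B+1$ is read along at most one
path in $K$. We call this {\it uniqueness of readings}.

\begin{lem}\label{intersect}
Let $K_1,K_2$ be factor graphs. The components of their fibre product over $R$
are factor graphs. Every embedded arc in the fibre product has length at most
$c(\vol K_1+\vol K_2+1)$, where $c$ depends only on $n$.
\end{lem}

\begin{proof}
The first claim holds because free factors are closed under intersection. Choose
$\Gamma\supset K_2$ and $B$ as above. Let $\hat\Gamma$ and $\hat R\supset K_1$ be
the covers of $\Gamma$ and $R$ corresponding to $\pi_1K_1$. The fibre product
embeds in $\hat\Gamma$. Let $\gamma$ be an embedded arc in it, and let $\Lambda$
be the smallest connected subgraph containing $\gamma$ and the core of
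$\hat\Gamma$. Then $\Lambda$ has at most $2n+2$ branch points.

Suppose that a subarc $\gamma'$ without branch points is longer than
$\vol K_1+2B+4$. It contains distinct vertices, at distance greater than $B$ from
its ends, with the same image in $K_1$. They are joined in $\Lambda$ by a reduced
path with trivial label. By Lemma \ref{bcc} this path cannot reach an end of the
legal arc $\gamma'$. So it is a subpath of $\gamma'$, which is absurd.
\end{proof}

\section{Nonstandard words}\label{nonstandard}

Let $T$ be Peano arithmetic together with the finitely many elementary facts
about words, finite graphs and free factors used in this paper. This theory is
recursively axiomatized and true in $\mathbb N$.

Let $M$ be an $\aleph_1$-saturated model of $T$, and let $D\in M$ be nonstandard.
From now on $F$, $X$, words, labelled graphs and their fundamental groups are
those of $M$. The rank $n$ is standard, and the words {\it finite} and
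{\it finitely many} have their standard meaning. A number is {\it bounded} if it
is at most $kD$ for some $k\in\mathbb N$, {\it tiny} if it is at most $D/k$ for
all $k\geq1$ in $\mathbb N$, and {\it long} if it is bounded but not tiny. We
apply these terms to words, paths and graphs through length and volume. The
points of $X$ at bounded distance from $1$, with distances divided by $D$ and
replaced by their standard parts, give an $\mathbb R$-tree $\mathcal T$. The
bounded elements of $F$ act on it.

The induction requires more general systems. A {\it system} $\Sigma$ has finitely
many unknowns and finitely many constraints of the following kinds.
\begin{itemize}
\item An {\it equation} in the unknowns and tiny constants.
\item A {\it membership constraint}: an unknown labels a path between two given
vertices of a given tiny factor graph.
\item A {\it generation constraint} $(\Delta,J)$. Here $J$ is a tiny factor
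graph, and $\Delta$ is a finite connected graph of the same rank. The vertices of
$\Delta$ are mapped to vertices of $J$, and its edges are labelled by unknowns or
tiny constants. We require each label to be a path in $J$ between the appropriate
vertices, and the induced map $\pi_1\Delta\to\pi_1J$ to be onto. This map is then
an isomorphism.
\end{itemize}

\begin{lem}\label{reduction}
Suppose that, for all $M$ and $D$, every system with a bounded solution has a
tiny solution. Then Theorem \ref{main} holds.
\end{lem}

\begin{proof}
Fix a system with bases, and let $\sigma_k$ be the sentence asserting that $C=k$
has the stated property. Suppose that $T$ proves no $\sigma_k$. By compactness,
in some $M$ there are parameters for which a shortest solution has length
$D>k(1+\sum|p_j|)$ for all $k\in\mathbb N$. The parameters and $R$ are then tiny.
Each listed tuple is a generation constraint $(\Delta,R)$ with $\Delta$ a rose.
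So there is a tiny solution, a contradiction. Hence a search through the theorems
of $T$ finds some $\sigma_k$, and this sentence is true.
\end{proof}

Suppose a bounded solution of $\Sigma$ is given. A {\it refinement} of $\Sigma$
is a system $\Sigma'$, with possibly more unknowns, such that the given solution
extends to a bounded solution of $\Sigma'$ and every solution of $\Sigma'$
restricts to one of $\Sigma$. For instance, we may declare a tiny value to be a
constant.

Let $\cK$ be the free factor system carried by the constant edges of $\Delta$.
The {\it complexity} of $(\Delta,J)$ is the pair $(\rk J,d)$, where $d$ is the
length of a longest chain of free factor systems from $\cK$ up to $\{\pi_1J\}$.
Pairs are ordered lexicographically. Systems are compared by the multisets of
complexities of their generation constraints. This order is well founded.

\section{Bands}\label{bands}

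An {\it interval} is an occurrence of a long subword. A {\it copy} of it is an
interval with the same or the inverse label. When we say that intervals are
covered, read, or copies of one another, we allow tiny errors at their ends.

Consider finitely many bounded reduced words satisfying finitely many equations.
A choice of cancellation scheme derives each equation from finitely many
{\it bands}, that is, equalities between subwords or their inverses. After
rescaling, the long bands form a finite system of partial isometries of a finite
union of compact real intervals. Imanishi's theorem \cite[Theorem 3.1]{GLP} says
that the complement of a finite set is a finite union of {\it components}. Each
component is a finite union of open intervals, invariant under the interiors of
the bands. It is either a {\it family}, whose intervals are permuted transitively
by the bands, or it is {\it minimal}, meaning that all its orbits are dense in
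it. We will use the following property.

\begin{itemize}
\item[$(*)$] If $I$ is any interval in a minimal component, then every interval
of that component is covered by finitely many copies of subintervals of $I$, with
long overlaps between consecutive ones.
\end{itemize}

\noindent This follows from compactness. The one-sided orbit of an endpoint is
infinite, so it enters the interior of the component.

Let $U$ be a union of components. Choose actual endpoints for its intervals,
inside any ends of bands at tiny distance. We may always move these endpoints a
further tiny distance inward. Cut all words at these points, at the ends of the
bands, and at the remaining deleted points. The long pieces in $U$ are called
{\it inner}. We regard the tiny pieces as constants.

Each overlap of a band with $U$ gives an equation $w=\tau w'\tau'$, where $w,w'$
are products of inner pieces and constants and $\tau,\tau'$ are tiny constants.
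Call these equations $E_U$. If we replace the inner pieces by any solution of
$E_U$ and keep all other pieces, then the bands still hold as equalities in $F$.
So do the original equations.

Let $\Gamma_U$ be the graph whose vertices are the cut points in $U$ and whose
edges are the inner pieces and the constants of $E_U$. The labels of finite paths
in $\Gamma_U$ form a groupoid $\mathcal N$. If $U$ is a single component, then
$\Gamma_U$ is connected. Let $N$ be a vertex group of $\mathcal N$, and let
$P_1,\dots,P_s$ be the subgroups given by the components of the subgraph formed
by the vertices and constants. These are finitely generated groups in the
standard sense.

\begin{lem}\label{component}
If $U$ is a component, then one of the following holds.
\begin{enumerate}
\item[(a)] The intervals of $U$ are read in a tiny immersed circle whose label is
not a proper power.
\item[(b)] $U$ is a family, and the solutions of $E_U$ are given by an arbitrary
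value of one inner piece.
\item[(c)] $N$ has a nontrivial free splitting in which each $P_i$ is elliptic.
\item[(d)] For every real $\epsilon>0$, some automorphism of $\mathcal N$ fixes
the vertices and constants and takes every inner piece to a word shorter than
$\epsilon D$.
\end{enumerate}
\end{lem}

\begin{proof}
If $U$ is a family, elimination reduces $E_U$ to equations
$x=\tau x^{\pm1}\tau'$. The exponent $-1$ is impossible, since $F$ acts on $X$
freely and without inversions. If some $\tau$ is nontrivial, then $x$ has a tiny
period and (a) holds. Otherwise (b) holds.

Let $U$ be minimal. If some interval in $U$ has a tiny period, then $(*)$ and the
Fine--Wilf periodicity theorem give (a). Suppose that none does. The lifts of the
intervals of $U$ form an $N$-invariant subtree $Y\subset\mathcal T$ with trivial
arc stabilizers. By $(*)$, $Y$ is indecomposable in the sense of \cite{Gu}. So
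the action is minimal, has dense orbits, and is not a nontrivial graph of actions
\cite[Section 1]{Gu}. Each $P_i$ fixes a point.

By Guirardel's structure theorem \cite[Theorem 5.1]{Gu}, either (c) holds, or $Y$
is a line, or $Y$ is dual to an arational measured foliation on a compact surface
with fundamental group $N$. A line with dense orbits would give an interval with
periods less than $\epsilon D$ for all $\epsilon$, hence with a tiny period.

In the surface case we use the shortening lemma of Rips and Sela
(\cite[Section 5]{RS}, see also \cite[Section 4]{RW}). Given $y\in Y$, a finite
set $V\subset N$ and $\eta>0$, it provides $\alpha\in\operatorname{Aut}(N)$,
acting by a conjugation on each point stabilizer, with $d(y,\alpha(g)y)<\eta$ for
all $g\in V$. Lift the components of the constant subgraph to points $y_i$ fixed
by $P_i$. Each inner piece runs from some $y_i$ to some $gy_j$. Let $V$ contain
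these elements $g$ and generators of the $P_i$.

If $P_i\neq1$ and $\alpha|_{P_i}$ is conjugation by $c_i$, then
$d(y,c_iy_i)<\eta$, because arc stabilizers are trivial. If $P_i=1$, choose $c_i$
with this property by density. Replacing each $g$ by $c_i^{-1}\alpha(g)c_j$
defines an automorphism of $\mathcal N$ fixing the constants. The new pieces have
length at most $3\eta$ in $\mathcal T$.
\end{proof}

We record a consequence for splittings. Let $\cX$ be a connected 2-complex
containing the words as edges, in which the cells meeting $U$ are the equations.
The bands subdivide $\cX$ into the presentation complex of $E_U$ and an outer
complex, which meet in vertices and constant edges. Add cells to the former to
make its fundamental group $N$, and apply van Kampen's theorem. We obtain the
following.

\begin{itemize}
\item[$(**)$] In case (c), the labelling of $\pi_1\cX$ factors through a quotient
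with a nontrivial free splitting, in which every connected subcomplex disjoint
from $U$ is elliptic. The same holds in case (b), unless the free piece separates
off a part that is simply connected in the quotient. In that event its value does
not affect the labels of loops based on the other side.
\end{itemize}

\begin{lem}\label{plain}
Let $J$ be a tiny factor graph, $L$ a finitely presented group, and $P\leq L$ a
finitely generated subgroup. Suppose that $h:L\to\pi_1J$ takes the generators of
$L$ to bounded words and those of $P$ to tiny words. Then some homomorphism
$L\to\pi_1J$ agrees with $h$ on $P$ and takes the generators of $L$ to tiny words.
\end{lem}

\begin{proof}
We use induction on the least number of generators of $L$. Regard a presentation
of $L$ as a set of equations, with the generators of $P$ as constants. By
induction in $M$, we may assume that $h$ is a shortest solution in $\pi_1J$. If
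it is not tiny, choose a component $U$. By uniqueness of readings, all edges of
$\Gamma_U$ are paths in $J$ with compatible endpoints.

In cases (b) and (d) of Lemma \ref{component} we get a shorter solution at once.
In case (a), uniqueness of readings shows that the circle maps to $J$. Now $E_U$
is a system of linear equations for winding numbers, with a standard matrix.
Smith normal form gives a solution bounded by a standard multiple of the constant
terms. This makes the inner pieces tiny, which again contradicts minimality.

In case (c), $(**)$ shows that $h$ factors through a quotient $L_0*L_1$ of $L$,
with $P$ mapping into $L_0$ and $L_1\neq1$. By Grushko's theorem, $L_0$ needs
fewer generators than $L$. The map $L\to L_0$ that kills $L_1$ lifts to a
finitely presented group $\hat L_0\to L_0$ with as few generators as $L_0$. Apply
the inductive hypothesis to $\hat L_0$ and the image of $P$.
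\end{proof}

\begin{prop}\label{nogen}
A system without generation constraints that has a bounded solution has a tiny
solution.
\end{prop}

\begin{proof}
Take a shortest solution. If it is not tiny, choose a component $U$. Consider $R$
and the factor graphs in the membership constraints on unknowns that meet $U$. By
$(*)$ and uniqueness of readings, every interval of $U$ is read in each of them,
compatibly with the bands.

Apply Lemma \ref{intersect} repeatedly, passing to a core each time. We find a
tiny factor graph $J$, mapping to all these graphs, in which the intervals of $U$
are read. Turn the edges of $\Gamma_U$ into loops by means of tiny paths in $J$.
Lemma \ref{plain} gives a tiny solution of $E_U$ by paths in $J$ with the same
endpoints as before. Substituting it preserves all constraints and reduces the
total length.
\end{proof}

\section{Irreducible constraints}\label{irreducible}

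Throughout this section, $(\Delta,J)$ is a generation constraint with a given
bounded solution. We regard $\Delta$ as a labelled graph and collapse edges with
empty label.

If all edges at a vertex begin with the same letter, cancel their longest common
initial segment $\kappa$. This is a refinement, with equations $x=\kappa x'$ and
a membership constraint in $J$. Afterwards either the vertex has two different
initial letters or an edge has disappeared. After finitely many steps every
vertex has two different initial letters. This property is preserved by folds.
We assume it from now on, and we replace $J$ by its core.

We call the long natural edges of $\Delta$ its {\it arcs} and label them by
unknowns. There are at most $3n$ of them. The rest of $\Delta$, including the
endpoints of the arcs, is a tiny subgraph $K$, which we label by constants. We
always fold $K$ until it is immersed, so its components are factor graphs. A
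bounded reduced path between vertices of $K$ is a finite product of arcs and
paths in $K$.

A {\it finite folding} of $\Delta$ is obtained by finitely many operations of two
kinds. We may fold an initial segment of an arc onto a path in $K$, or we may
identify equal initial segments at two ends of arcs. Both are refinements. The
first introduces an equation $x=ux'$ and a membership constraint for $u$. The
second introduces equations $x=cx'$ and $y=cy'$. Legal paths remain legal.

We call the constraint {\it reducible} if, in some refinement, it is replaced by
equations, membership constraints and generation constraints of smaller
complexity. For the rest of this section we assume that it is {\it irreducible}.
Then every finite folding is irreducible and has the same system $\cK$. Moreover
$\cK\neq\{\pi_1J\}$, since otherwise membership constraints would suffice.

\begin{lem}\label{nointermediate}
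Let $\cZ$ be a free factor system of $\pi_1J$ that carries $\cK$. If its cores
over $J$ are tiny and its cores over $\Delta$ are bounded, then $\cZ=\cK$ or
$\cZ=\{\pi_1J\}$.
\end{lem}

\begin{proof}
Suppose not, and let $J_i$ and $\Delta_i$ be the cores. Attach finitely many arcs
to $\bigsqcup\Delta_i$, at vertices lying over $K$, to get a homotopy equivalence
$Q_0\to\Delta$. By Lemma \ref{complete} we may take their images to be bounded.
So the labels of $Q_0$ are new unknowns, given by equations as finite products of
arcs of $\Delta$ and paths in $K$. The relabelled $\Delta$ generates $\pi_1J$
whenever the relabelled $Q_0$ does.

For each of the finitely many vertices $v$ of $\Delta_i$, choose a bounded path
$\kappa_v$, in the corresponding cover of $J$, from the image of $v$ to a base
vertex of $J_i$. Regard $\kappa_v$ as an unknown path in $J$. Replace the label
$y$ of each edge of $Q_0$ from $v$ to $v'$ by $\kappa_v^{-1}y\kappa_{v'}$. This
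gives generation constraints $(\Delta_i,J_i)$ of smaller rank. Replacing each
$\Delta_i$ in $Q_0$ by the constant graph $J_i$ gives a generation constraint
$(Q,J)$ whose constant edges carry $\cZ$. Together they imply the original
constraint, so it is reducible.
\end{proof}

\begin{lem}\label{small}
For every real $\epsilon>0$, some finite folding of $\Delta$ has volume less than
$\epsilon D$.
\end{lem}

\begin{proof}
Choose successive finite foldings $\Delta_t$, $t\in\mathbb N$, such that no finite
folding of $\Delta_t$ reduces its volume by more than $D/t$. Suppose that the
rescaled volumes have a positive limit. After passing to a subsequence, the
rescaled lengths of the arcs converge. Call an arc {\it big} if its limit is
positive. A fold can reach the midpoint of an arc only after half of that arc has
been identified with other edges. So for large $t$, further finite foldings do
not touch the midpoints of the big arcs.

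The complements of the big arcs therefore carry an increasing sequence of free
factor systems, which stabilizes. Their rescaled volumes tend to zero, so the
stable system has tiny cores over $J$. It is proper because $\Delta_t$ has no
vertex of valence one. By Lemma \ref{nointermediate} it equals $\cK$.

Now cut $\Delta_t$ at the midpoints of its big arcs. Each resulting component is
an immersed tiny graph with finitely many natural edges attached as trees. Adding
these edges one at a time, we make it immersed by a finite folding. Since the
midpoints are untouched, the whole graph is now immersed. It therefore equals
$J$, which is tiny. This is a contradiction.
\end{proof}

We say that a statement holds in {\it deep} foldings if it holds in all finite
foldings of sufficiently small rescaled volume. By Lemma \ref{bcc}, if two legal
paths have images in $\tilde J$ with a long overlap, then in deep foldings they
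share all but arbitrarily small end portions of that overlap.

A long legal path in $\Delta$ is {\it absorbed} if its label is read in $K$, up to
tiny ends. Otherwise it is {\it active}. These notions depend only on the label
and are unchanged by finite folding.

\begin{lem}\label{active}
\begin{enumerate}
\item An absorbed interval lies in $K$, up to tiny ends, in some finite folding.
An interval covered by finitely many absorbed intervals is absorbed.
\item Some arc is active. Every active interval contains two disjoint active
intervals.
\item An active interval has no tiny period.
\end{enumerate}
\end{lem}

\begin{proof}
In a deep folding, the middle of an absorbed interval lies in $K$. Working outward
from the middle, we fold the rest onto $K$ in finitely many steps. A tiny path
between points of $K$ lies in $K$, since arcs are long. This proves (1).

If all arcs were absorbed, some finite folding would be tiny, and we would have
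$\cK=\{\pi_1J\}$. Next, let $I$ be active. By uniqueness of readings, the union of
its absorbed initial segments is absorbed, and likewise for final segments. These
two unions do not meet, by (1). Cutting between them proves (2).

If an interval has a tiny period, then in a deep folding its middle winds around
a tiny loop. This loop lies in $K$, which proves (3).
\end{proof}

Lift an active interval $I$ to $\tilde J$. Let $H(I)$ be the subgroup of $\pi_1J$
generated, in the standard sense, by the elements $g$ for which $I\cap gI$
contains an active interval. Let $A(I)$ be the largest support of a finitely
generated subgroup of $H(I)$.

\begin{prop}\label{fill}
Every active interval $I$ satisfies $A(I)=\pi_1J$. Consequently:
\begin{enumerate}
\item in deep foldings, $I$ maps onto $\Delta$;
\item a reading of $I$ in a tiny factor graph $K'$ factors through a map
$J\to K'$, and $\rk K'\geq\rk J$.
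\end{enumerate}
\end{prop}

\begin{proof}
First, $H(I)$ is not conjugate into a member of $\cK$. Indeed, choose many
separated active subintervals in the interior of $I$. In a deep folding each of
them meets some arc in an active interval. So $I$ crosses an active arc twice in
the same direction. The element identifying the two crossings lies in $H(I)$ and
is not conjugate into $K$.

Suppose that $A(I)\neq\pi_1J$. Passing to a subinterval, we may assume that all
active subintervals have the same group $A$. Finitely many self-overlaps of any
such subinterval $I'$ generate a group with support $A$. This group is carried by
a quotient graph of $I'$. By Lemma \ref{support}, the core $J^0$ of $A$ over $J$
has volume at most the length of $I'$. Since $I'$ can be arbitrarily short, $J^0$
is tiny.

Project $I$ to the cover of $J$ corresponding to $A$. The parts outside $J^0$ are
embedded, so they contain no active interval. Removing them, we may assume that
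$I$ is read in $J^0$. Pass to a deep folding, and shorten $I$ slightly so that it
ends in $K$. Let $\Delta^0$ be its image in the cover of $\Delta$ corresponding to
$A$. Its fundamental group is a free factor of $A$ with support $A$, so it is $A$.
We can describe $\Delta^0$ as a finite graph whose edges are arcs of $\Delta$ and
unknown paths in $K$. Thus $(\Delta^0,J^0)$ is a generation constraint of smaller
rank.

Form $Q$ from $\Delta$ as follows. Delete the arcs used by $\Delta^0$, add $J^0$,
identify the two images of each vertex of $\Delta^0$, and fold the tiny part.
There is a map $\Delta\to Q$ sending each deleted arc into $J^0$. Every path in
$J^0$ between identified vertices has the same reduced label as a path in
$\Delta^0$. Hence $\Delta\to Q$ is onto on fundamental groups, and $Q\to J$ is a
homotopy equivalence. The same observation applies to any other solution of
$(\Delta^0,J^0)$. So $(\Delta^0,J^0)$ and $(Q,J)$, with membership constraints,
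imply $(\Delta,J)$. The tiny part of $Q$ carries both $\cK$ and $A$, so the
constraint is reducible. This contradiction proves the first assertion.

In a deep folding, the image of $I$ carries a subgroup with support $\pi_1J$,
which gives (1). For (2), uniqueness of readings gives $H(I)\leq\pi_1K'$. Hence
$\pi_1J$ is a free factor of $\pi_1K'$, and the core graph $J$ maps to $K'$.
\end{proof}

\section{Shortening}\label{shortening}

The following proposition is the main technical result. Given a set of points of
$\Delta$, we consider the groupoid with these objects whose morphisms are the
reduced paths in $J$ between their images. All automorphisms of this groupoid are
understood to fix the objects and to belong to $M$.

\begin{prop}\label{shorten}
Let $(\Delta,J)$ be irreducible. Let $\Pi$ be obtained from $K$ by adding finitely
many points of $\Delta$ as vertices, and finitely many edges that represent
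bounded paths in $\Delta$ with tiny labels. Let $w_1,\dots,w_m$ be bounded legal
paths between vertices of $\Pi$, with $w_1$ active. Then the groupoid on the
vertices of $\Pi$ has an automorphism $\phi$ that fixes all paths in $\Pi$ and
satisfies
$$\sum_i|\phi(w_i)|<\sum_i|w_i|.$$
\end{prop}

\begin{proof}
Let $\cZ$ be the support of the groups of the components of $\Pi$. By Lemma
\ref{support}, its cores are tiny over $J$ and bounded over $\Delta$. Lemma
\ref{nointermediate} leaves two cases.

\medskip
\noindent{\it Case 1: $\cZ=\cK$.} We choose paths $\kappa_v$ in $\Delta$ from the
vertices $v$ of $\Pi$ to $K$, such that $\kappa_v^{-1}\tau\kappa_{v'}$ is
homotopic into $K$ for every edge $\tau$ of $\Pi$ from $v$ to $v'$. It suffices to
do this at one vertex of each component of $\Pi$, and then to extend along a
spanning tree.

If the component has nontrivial group, this group preserves a lift of a component
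of $K$. It contains a nontrivial tiny element represented by a bounded path in
$\Delta$. The axis of that element passes at tiny distance from $v$ in
$\tilde J$. So we can take $\kappa_v$ bounded, with tiny label. If the group is
trivial, we take a path along an arc to $K$, chosen afresh in each folding.

A bounded path has finitely many illegal turns. Their number does not increase
when we fold and tighten. By Lemma \ref{bcc}, each legal segment of a reduced path
with tiny label has length at most twice the volume, plus a tiny amount. Hence
there is $c\in\mathbb N$ such that, in every finite folding $\Delta'$ of volume
$B$, all $\kappa_v$ have length at most $cB$.

By Lemma \ref{complete}, the arcs of $\Delta'$ can be relabelled by tiny words so
as to define an automorphism $\phi_0$ fixing its tiny subgraph $K'$. For a path $w$
from $v$ to $v'$, put
$$\phi(w)=\kappa_v\,\phi_0(\kappa_v^{-1}w\kappa_{v'})\,\kappa_{v'}^{-1}.$$
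This is an automorphism fixing $\Pi$. Up to a tiny error, $|\phi(w_i)|$ is at most
$4cB$ plus the length that $w_i$ spends in $K'$.

Choose $4cm+1$ disjoint active intervals in $w_1$. If $\Delta'$ is deep, each of
them maps onto $\Delta'$, by Proposition \ref{fill}. So $w_1$ spends length at
least $(4cm+1)B$ outside $K'$, up to a tiny error. Since $B$ is long, the total
length decreases.

\medskip
\noindent{\it Case 2: $\cZ=\{\pi_1J\}$.} Let $G\leq\pi_1\Delta$ consist of the
loops that cross arcs finitely many times. As an abstract group, $G$ is the free
product of the fundamental groups of the components of $K$ and a free group of
finite rank.

We claim that $G$ has no nontrivial free splitting in which the groups of the
components of $\Pi$ are elliptic. By Kurosh's theorem, each factor would be
generated by conjugates of groups of $K$ and finitely many further elements, with
ranks adding up to $\rk J$. The same generators would then give a free splitting
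of $\pi_1J$ in $M$, contrary to the assumption on $\cZ$.

Subdivide the arcs at the vertices of $\Pi$. Write each $w_i$ and each added edge
of $\Pi$ as a finite product of subarcs and paths in $K$. These equations define a
2-complex $\cX$ containing $\Delta$ and $\Pi$. Here we replace each component of
$K$ by a complex with the same abstract fundamental group, so that $\pi_1\cX=G$.

Form the bands of these equations, and choose a component $U$ containing an active
subinterval of $w_1$. By $(*)$ and Lemma \ref{active}, every interval of $U$
contains a copy of an active interval. So $U$ avoids the paths in $K$, and case
(a) of Lemma \ref{component} does not occur. The labelling is injective on $G$, so
$(**)$ excludes case (c). It also shows that in case (b) we may replace the free
piece by a tiny path in $J$ without changing the labels of loops.

In case (d) we replace the inner pieces by much shorter ones, and the set of
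labels of loops in $\cX$ is again unchanged. Every loop in $\cX$ is homotopic into
$\Delta$. So in both remaining cases the relabelled $\Delta$ generates $\pi_1J$
and defines an automorphism $\phi$ fixing $\Pi$. Only inner pieces have changed,
and all of them have become shorter. At least one lies in $w_1$.
\end{proof}

The next lemma lets one automorphism serve several constraints.

\begin{lem}\label{merge}
Let $(\Delta,J)$ and $(\Delta',J')$ be irreducible, with tiny subgraphs $K$ and
$K'$, and with $\rk J'\leq\rk J$. Suppose that an arc of $\Delta'$ contains a copy
of an active interval $I$ of $\Delta$. After finite foldings of both graphs, we
can add finitely many equations and membership constraints with the following
property. A solution of these and of $(\Delta,J)$ also satisfies $(\Delta',J')$,
provided that the new unknowns constrained to $K$ or $K'$ keep their given values.
\end{lem}

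\begin{proof}
By Proposition \ref{fill}, $\pi_1J$ is a free factor of $\pi_1J'$, so $J=J'$. The
components of $K'$ have smaller rank, so $I$ is also active for $\Delta'$. Fold
$\Delta'$ deeply, and shorten $I$ slightly so that it begins and ends with whole
arcs.

Let $\Theta$ consist of disjoint copies of the arcs of $\Delta'$, together with one
edge for each passage of $I$ through $K'$. This edge joins the ends of the
adjacent arcs and is labelled by the corresponding path in $K'$. By Proposition
\ref{fill}, $\Theta$ is connected and the image of $\pi_1\Theta$ lies in no proper
free factor of $\pi_1J$.

This image is generated by finitely many elements, each identifying two crossings
of an arc by $I$. These are long overlaps. So in a deep folding of $\Delta$ the
generators are represented by bounded loops, after conjugation by a subword of
$I$. We add equations expressing them as finite products of arcs of $\Delta$ and
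paths in $K$. We also add membership constraints for the paths in $K$ and $K'$,
and require the conjugating word and the arcs of $\Delta'$ to be paths in $J$.

Consider another solution as in the statement. The new labels of $\Delta$ differ
from the old ones by an automorphism of $\pi_1J$. By the added equations, it
induces an automorphism $\Psi$ of the groupoid on the vertices of $\Theta$, taking
the old labels of $\Theta$ to the new ones.

Let $\Theta_1,\dots,\Theta_s$ be the components of $\Theta$ minus its open arcs,
and let $A_i$ be their groups of labels. Then $\Psi$ fixes all paths in each
$\Theta_i$. We cannot replace a component of $K'$ by a homotopy equivalent graph,
reattaching the arcs, so that the image of $\Theta$ misses an edge of the core.
This has three consequences:
\begin{itemize}
\item a contractible component of $K'$ receives only one $\Theta_i$;
\item if $\Theta_i$ maps to a noncontractible component, then $A_i\neq1$;
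\item the support of the $A_i$ is the system $\cK'$ carried by $K'$.
\end{itemize}

For vertices $u,v$ of $\Theta$ over the same component of $K'$, let $K'(u,v)$ be
the set of labels of paths in $K'$ between them. We claim that $\Psi$ preserves
this set. For a contractible component, this follows from the first consequence.
By the third, $\Psi$ preserves $\cK'$. For a noncontractible component,
malnormality shows that $K'(u,u)$ is the only conjugate of a member of $\cK'$ that
contains the group $A_i$ at $u$. It also shows that $K'(u,v)$ consists of the
morphisms conjugating $K'(v,v)$ to $K'(u,u)$. This proves the claim.

Hence $\Psi$ maps the old labels of loops in $\Delta'$ onto the new ones, and these
form all of $\pi_1J$.
\end{proof}

\section{Proof of the main theorem}

By Lemma \ref{reduction}, Theorem \ref{main} is a consequence of the following
statement.

\begin{prop}
Every system with a bounded solution has a tiny solution.
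\end{prop}

\begin{proof}
We use induction on the complexity of the system $\Sigma$. Proposition \ref{nogen}
deals with systems without generation constraints. Otherwise take a solution of
least total length, which exists by induction in $M$. If some generation
constraint is reducible for this solution, the inductive hypothesis applies to a
refinement and we are done. So suppose that all are irreducible. We will construct
a shorter solution of $\Sigma$.

Prepare all generation constraints as in Section \ref{irreducible}, and choose
$(\Delta,J)$ with $\rk J$ maximal. Call a word {\it affected} if it contains a copy
of an active subinterval of an arc of $\Delta$. By Lemma \ref{active}, this notion
is unchanged by finite foldings of $\Delta$. Apply Lemma \ref{merge} to every other
generation constraint that has an affected arc.

Form the bands of all the equations now present. For the equations introduced by
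preparing and folding, we use the obvious cancellation schemes. Let $U$ be the
union of the components that contain an active subinterval of an arc of $\Delta$.
The arcs of $\Delta$ are linked by bands to subwords of the unknowns of $\Sigma$.
So some inner piece lies in one of these unknowns. By $(*)$ and Lemma
\ref{active}, every inner piece is affected. Every other long piece of an arc of
$\Delta$ is absorbed.

Each interval of $U$ is covered by finitely many overlapping copies of
subintervals of arcs. Hence, in a deep folding $\Delta^*$ of $\Delta$, it labels a
legal path, and we can arrange that paths related by a band share a point in their
middles. For intervals inside arcs of $\Delta$ we use the given paths. It follows
that every constant of $E_U$ is represented by a bounded path in $\Delta^*$: go
forward along one interval to a shared point, and back along the other. By Lemma
\ref{active}, we may also assume that the absorbed pieces of arcs of $\Delta$ lie
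in the tiny subgraph $K^*$ of $\Delta^*$, up to tiny ends.

Let $\Pi$ be obtained from $K^*$ by adding the cut points of $U$ and of the arcs of
$\Delta$, together with edges for the following paths:
\begin{itemize}
\item the constants of $E_U$ and the constant edges of $\Delta$;
\item the tiny pieces of arcs of $\Delta$, and the tiny ends of their absorbed
pieces.
\end{itemize}
Apply Proposition \ref{shorten} to $\Delta^*$, $\Pi$, and the inner pieces that lie
in unknowns of $\Sigma$. These pieces are active. Replace every inner piece by its
image under the resulting automorphism $\phi$, and keep all other pieces. We check
the constraints.

\begin{enumerate}
\item Since $\phi$ fixes the constants of $E_U$, the new pieces satisfy $E_U$. So
all equations hold.

\item Suppose that an inner piece lies in an unknown constrained to a tiny factor
graph $K'$. By Proposition \ref{fill}, its reading in $K'$ factors through a map
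$J\to K'$. The new piece is a path in $J$ with the same endpoints. So all
membership constraints hold.

\item Every edge of $\Delta$ is a product of inner pieces and paths in $\Pi$. Its
new label is therefore the image of its old label under $\phi$. So $(\Delta,J)$
holds.

\item Generation constraints without affected arcs are unchanged. For the others,
the components of the tiny subgraphs in Lemma \ref{merge} have rank less than
$\rk J$. By Proposition \ref{fill}, paths in them are not affected, so they keep
their values. Lemma \ref{merge} shows that these constraints hold.
\end{enumerate}

We have obtained a solution of $\Sigma$, and Proposition \ref{shorten} shows that
it is shorter than the one we chose. This contradiction completes the induction.
\end{proof}

\begin{thebibliography}{BFH00}

\bibitem[BFH97]{BFH1} M. Bestvina, M. Feighn and M. Handel, Laminations, trees,
and irreducible automorphisms of free groups, {\it Geom. Funct. Anal.} 7 (1997).

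\bibitem[BFH00]{BFH2} M. Bestvina, M. Feighn and M. Handel, The Tits alternative
for $\mathrm{Out}(F_n)$ I, {\it Ann. of Math.} 151 (2000).

\bibitem[Bri00]{Br} P. Brinkmann, Hyperbolic automorphisms of free groups,
{\it Geom. Funct. Anal.} 10 (2000).

\bibitem[CG10]{CG} A. Clifford and R. Z. Goldstein, Subgroups of free groups and
primitive elements, {\it J. Group Theory} 13 (2010).

\bibitem[DFNT26]{DFNT} V. Diekert, A. E. Frid, S. Natterer and A. Thumm, Twisted
equations and palindrome length, arXiv:2610.14536.

\bibitem[DGH05]{DGH} V. Diekert, C. Guti\'errez and C. Hagenah, The existential
theory of equations with rational constraints in free groups is PSPACE-complete,
{\it Inform. and Comput.} 202 (2005).

\bibitem[DS84]{DS} L. van den Dries and K. Schmidt, Bounds in the theory of
polynomial rings over fields. A nonstandard approach, {\it Invent. Math.} 76
(1984).

\bibitem[GJLL98]{GJLL} D. Gaboriau, A. Jaeger, G. Levitt and M. Lustig, An index
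for counting fixed points of automorphisms of free groups, {\it Duke Math. J.} 93
(1998).

\bibitem[GLP94]{GLP} D. Gaboriau, G. Levitt and F. Paulin, Pseudogroups of
isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees,
{\it Israel J. Math.} 87 (1994).

\bibitem[Gui08]{Gu} V. Guirardel, Actions of finitely generated groups on
$\mathbb R$-trees, {\it Ann. Inst. Fourier} 58 (2008).

\bibitem[KM13]{KM} O. Kharlampovich and A. Myasnikov, Definable sets in a
hyperbolic group, {\it Internat. J. Algebra Comput.} 23 (2013).

\bibitem[KV12]{KV} O. Kharlampovich and A. Vdovina, Linear estimates for solutions
of quadratic equations in free groups, {\it Internat. J. Algebra Comput.} 22
(2012).

\bibitem[Mak82]{Ma} G. S. Makanin, Equations in a free group, {\it Izv. Akad. Nauk
SSSR Ser. Mat.} 46 (1982).

\bibitem[Nie17]{Ni} J. Nielsen, Die Isomorphismen der allgemeinen, unendlichen
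Gruppe mit zwei Erzeugenden, {\it Math. Ann.} 78 (1917).

\bibitem[RW19]{RW} C. Reinfeldt and R. Weidmann, Makanin--Razborov diagrams for
hyperbolic groups, {\it Ann. Math. Blaise Pascal} 26 (2019).

\bibitem[RS94]{RS} E. Rips and Z. Sela, Structure and rigidity in hyperbolic
groups I, {\it Geom. Funct. Anal.} 4 (1994).

\bibitem[Sta83]{St} J. R. Stallings, Topology of finite graphs, {\it Invent. Math.}
71 (1983).

\bibitem[Whi36]{Wh} J. H. C. Whitehead, On equivalent sets of elements in a free
group, {\it Ann. of Math.} 37 (1936).

\end{thebibliography}

\end{document}
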